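\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}
\newtheorem{Lm}{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Rem}{Remark}
\newtheorem*{Nota}{Notation}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ee}{\mathrm e}
\newcommand{\I}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\id}{\operatorname{id}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\att}{\mathrm{att}}
\newcommand{\up}{\mathrm{up}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\rL}{\mathrm L}
\newcommand{\rR}{\mathrm R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\ze}{\zeta}

\begin{document}

\begin{center}
{\bf\LARGE Parametric resurgence of parabolic implosion}
\end{center}
\begin{center}
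Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
When the multiplier of a holomorphic germ leaves a root of unity, the dynamics is described by the perturbed Fatou coordinates and horn maps, from which near-parabolic renormalization is built. We prove that, at every non-degenerate resonance, these are Borel sums of resurgent series in the parameter, and we determine their Stokes phenomenon to all exponential orders. We deduce a criterion for the divergence of the perturbation series, a formula for its large-order behaviour in terms of the \'Ecalle-Voronin invariants, and a resurgent expansion of the Koenigs linearization at roots of unity.
\end{abstract}

\section{Resurgence of the perturbed Fatou coordinates and horn maps}

Fix a primitive $q$-th root of unity $\lambda_0$, $q\ge1$, and consider a holomorphic family of germs
\[
F_t(z)=\lambda_0\,\ee^{t/q}z+O(z^2),\qquad (z,t)\in(\C^2,0).
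\]
Put $g_t=F_t^{\circ q}$. We assume that the resonance is \emph{non-degenerate}, i.e.\ that $g_0(z)-z$ vanishes to order exactly $q+1$. For $q=1$ this is the unfolding of a simple parabolic germ, and the family $\lambda z+z^2$ is an example for every $\lambda_0$. The non-zero fixed points of $g_t$ lie on a curve $t=\mathrm{const}\cdot z^q(1+O(z))$. After a change of the coordinate $z$, independent of $t$, we thus have
\[
g_t(z)=z+z(t-z^q)W(z,t),\qquad W(0,0)=1 .
\]
The parabolic point splits into the origin, with $g_t'(0)=\ee^t$, and the cycle $\{z^q=t\}$. The multiplier $\mu(t)$ of this cycle is holomorphic in $t$, and $\log\mu(t)=-qt+O(t^2)$.

\begin{Nota}
Let $k\in\{0,\dots,q-1\}$ be such that $\lambda_0^k=\ee^{2\pi\I/q}$. We set
\[
c=\frac{4\pi^2}{q},\qquad \om=\frac{2\pi\I}{qt},\qquad
\om_0=\om+\frac kq,\qquad \om_1=-\frac{2\pi\I}{\log\mu(t)},
\]
so that $\kappa=\om_1-\om_0$ is holomorphic at $t=0$. We write $e_m(X)=\ee^{2\pi\I mX}$ and $T_\tau(X)=X+\tau$, and we often omit the symbol $\circ$. Finally,
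\[
S^+=\{-\tfrac\pi2<\arg t<\tfrac{3\pi}2\},\qquad
S^-=\{-\tfrac{3\pi}2<\arg t<\tfrac\pi2\}.
\]
A \emph{pair} $\ph=(\ph^+,\ph^-)$ consists of two functions such that $\ph^\pm$ is holomorphic and bounded for $t$ small in each closed subsector of $S^\pm$.
\end{Nota}

Let $\Theta^s$ be the flow of $z(t-z^q)\partial_z$. Since $F_t$ permutes the points of the cycle, it multiplies them by $\lambda_0$. Hence $g_t(z)-z$ and $\lambda_0^{-1}F_t(z)-z$ are divisible by $z(t-z^q)$, and the implicit function theorem gives holomorphic germs $a,b$ with
\[
g_t(z)=\Theta^{1+a(z,t)}(z),\qquad F_t(z)=\lambda_0\Theta^{b(z,t)}(z),\qquad a(0,t)=0 .
\]
The flow is a translation in the variable $Z$ defined by
\begin{equation}\label{time}
z^{-q}=\frac{1-\ee^{-qtZ}}{t}\qquad(z^{-q}=qZ\ \text{ if }t=0).
\end{equation}
For $R$ large, let $M_t$ be the surface of all $(Z,z)$ satisfying \eqref{time} and $\operatorname{dist}(Z,\om\Z)>R$. It is a $q$-sheeted covering of a plane with a row of \emph{holes}, and $|z|^q=O(|t|+1/R)$ on it. Therefore $g_t$ lifts to a map $Z\mapsto Z+1+a$, where $a$ and $\dd a/\dd Z$ are as small as we wish for $R$ large and $t$ small. This lift commutes with the lift $Z\mapsto Z+b$ of $F_t$ and with the symmetry $\vartheta(Z,z)=(Z+\om,z)$.

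The following lemma is classical \cite{Sh,MRR}.

\begin{Lm}\label{LemFatou}
Given $\delta,\varepsilon>0$, there are $\eta,r>0$ with the following property. Let $V$ be an open half-plane, or a strip of width $>2r$, whose boundary has direction $\theta\in[\delta,\pi-\delta]$. Let $g=\id+1+a$ be holomorphic in $V$, with $|a|,|a'|\le\eta$. Then there is a univalent $\Phi\colon V\to\C$ which satisfies $\Phi\circ g=\Phi+1$ and induces a bijection from the set of orbits onto $\C/\Z$. It is unique up to an additive constant, and $|\Phi'-1|\le\varepsilon$ at distance $\ge r$ from $\partial V$. Once normalized at a point, it depends holomorphically on parameters, and continuously on $a$ for locally uniform convergence.
\end{Lm}

\begin{proof}
Take a line $\ell$ of direction $\theta$ well inside $V$. The map $Z+x\mapsto Z+x(1+a(Z))$, for $Z\in\ell$ and $0\le x\le1$, sends the strip between $\ell$ and $\ell+1$ quasiconformally onto the strip between $\ell$ and $g(\ell)$. Its Beltrami coefficient is $O(\eta/\delta)$ and holomorphic in $a$. The Ahlfors-Bers theorem gives $\Phi$ on the second strip, with the stated dependence. As $g$ is injective and each orbit crosses this strip once, $\Phi$ extends univalently to $V$. It is unique because automorphisms of $\C/\Z$ fixing the ends are translations. Koebe's distortion theorem gives $\Phi'(Z)\,(g(Z)-Z)=1+O(1/r)$.
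\end{proof}

We call $\Phi$ the Fatou coordinate of $V$, or of $\ell$, and we extend it along orbits. Two facts will be used repeatedly.
\begin{itemize}
\item If a line is moved continuously in $M_t$, at distance $>r$ from the holes and with direction in $[\delta,\pi-\delta]$, the orbits identify the quotient cylinders. Its Fatou coordinate thus changes only by a constant. By uniqueness, $\vartheta$ and $F_t$ carry Fatou coordinates to Fatou coordinates.
\item By Koebe's theorem, a univalent map commuting with $T_1$ in $\{\IM X>Y\}$ has the form $\id+\sum_{m\ge0}a_me_m$, with $|a_m|\le C\ee^{2\pi m(Y+1)}$ for $m\ge1$ and $C$ universal. We call $a_0$ its \emph{constant term}. The same holds in lower half-planes.
\end{itemize}

When $t$ lies in a closed subsector of $S^\pm$, the angle $\arg(\pm\om)$ stays in a compact subset of $(-\pi,\pi)$. The direction $\theta=\frac12(\pi+\arg(\pm\om))$ is then uniformly transverse both to $\R$ and to $\om\R$. For $X_0\gg R$ and $t$ small, the lines $X_0+\ee^{\I\theta}\R$ and $-X_0+\ee^{\I\theta}\R$ are the axes of wide strips avoiding the holes, and the only hole between them is the one at~$0$. Lift the first line to $\ell^\att\subset M_t$ so that $z$ is nearly real positive at $X_0$. Lift the second one in two ways, $\ell^\up$ and $\ell^\low$, reached from $\ell^\att$ by passing above and below this hole. Denote their Fatou coordinates by $\Phi^\att,\Phi^\up,\Phi^\low$.

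Fix an attracting petal $\cP=\{\RE z^{-q}>R_0,\ |\arg z|<\frac\pi{2q}\}$ of $g_0$ and a point $z_0\in\cP$. For $z\in\cP$, $X_0$ large and $t$ small, the orbit of $z$ crosses $\ell^\att$ after a bounded number of steps.

\begin{Def}
The \emph{perturbed Fatou coordinate} $\Phi(z,t)$, $z\in\cP$, is the extension of $\Phi^\att$, normalized by $\Phi(z_0,t)=0$. The \emph{perturbed horn maps} are the transitions along the orbits passing above and below the hole at $0$:
\[
U=\Phi^\att\circ(\Phi^\up)^{-1}=\id+\sum_{m\ge1}A_m(t)\,e_m,\qquad
D=\Phi^\att\circ(\Phi^\low)^{-1}=\id+\sum_{m\ge1}A_{-m}(t)\,e_{-m},
\]
where $\Phi^\up$ and $\Phi^\low$ are normalized so that there are no constant terms.
\end{Def}

These objects depend on the choice of $S^+$ or $S^-$ but, for small $t$, not on $R$, $X_0$ or small changes of $\theta$. They are thus holomorphic in $t$. With the provisional normalization $\Phi^\up(-X_0)=-X_0$, the function $U-\id$ is bounded on a horizontal line of fixed height, hence so is its constant term. It follows that $U$ and $D$ are univalent in half-planes independent of $t$, and $|A_m|\le C^{|m|}$, uniformly on each closed subsector. So $A_m$ and $\Phi(z)=\Phi(z,\cdot)$ are pairs. As $t\to0$, they tend to the \'Ecalle-Voronin invariants and the attracting Fatou coordinate of $g_0$.

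\begin{Th}\label{ThRes}
Let $\ph$ be one of the pairs $A_m$, $m\in\Z^*$, or $\Phi(z)$, $z\in\cP$. Then $\ph^+$ and $\ph^-$ have the same asymptotic expansion $\tilde\ph=\sum_{n\ge0}\ph_nt^n$. Its Borel transform $\hat\ph=\sum_{n\ge1}\ph_n\frac{\ze^{n-1}}{(n-1)!}$ is $c\Z$-resurgent: it converges for $|\ze|<c$ and extends analytically along every path of $\C\setminus c\Z$ starting near $0$.

Moreover, every branch of $\hat\ph$ has at most exponential growth along non-horizontal half-lines, and
\[
\ph^\pm(t)=\ph_0+\int_0^{\ee^{\pm\I\alpha}\infty}\ee^{-\ze/t}\hat\ph(\ze)\,\dd\ze,\qquad 0<\alpha<\pi .
\]
\end{Th}

\noindent
The near-parabolic renormalization of $F_t$ is a horn map composed with a translation, read in the coordinate $\ee^{2\pi\I X}$ \cite{IS}. Theorem~\ref{ThRes} thus says that, once its multiplier is factored out, its Taylor coefficients are resurgent in the rotation number. The proof will also express every branch of $\hat\ph$ in terms of the series $\tilde A_m$ and $\tilde\Phi(z)$ themselves. It begins with a general criterion.

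\begin{Lm}\label{LemCrit}
Let $\cA$ be an algebra of pairs. Suppose that, for each $\ph\in\cA$ and each of the two real half-lines, there are $\psi_1,\psi_2,\ldots\in\cA$ such that, as $t\to0$ on this half-line,
\begin{equation}\label{jump}
\ph^-(t)-\ph^+(t)=\sum_{1\le n<N}\ee^{-nc/|t|}\,\psi_n^+(t)+O(\ee^{-Nc/|t|})\qquad\text{for all }N .
\end{equation}
Then the conclusions of Theorem~\ref{ThRes} hold for every $\ph\in\cA$.
\end{Lm}

\begin{proof}
By the Phragm\'en-Lindel\"of principle, $J=\ph^--\ph^+$ is exponentially small on the closed subsectors of $\{\RE t\ne0\}$. We use two standard theorems \cite{LR}. Bounded holomorphic functions on sectors covering a punctured disc, with exponentially small differences, have a common $1$-Gevrey expansion (Ramis-Sibuya). A function with a $1$-Gevrey expansion in a sector of opening $>\pi$ is its Borel sum in the bisecting direction (Watson). Hence $\hat\ph$ extends to the upper and lower half-planes as functions $\hat\ph^\uparrow$ and $\hat\ph^\downarrow$, of exponential growth in closed subsectors, whose Laplace transforms give $\ph^+$ and $\ph^-$.

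For small $r$, the function equal to $\ph^\pm$ on $\{|t|<r,\ \pm\IM t>0\}$ differs from $-\frac1{2\pi\I}\int_{-r}^r\frac{J(s)}{s-t}\dd s$ by a function holomorphic at $0$. Therefore
\begin{equation}\label{CH}
\hat\ph(\ze)=-\frac1{2\pi\I}\int_{-r}^rJ(s)\,\ee^{\ze/s}\,\frac{\dd s}{s^2}+\text{entire function},\qquad|\RE\ze|<c .
\end{equation}
Fix $N$ and insert \eqref{jump}. The remainder contributes a function holomorphic for $|\RE\ze|<Nc$. Consider the $n$-th term on $(0,r]$, and put $\psi=\psi_n$ and $\xi=\ze-nc$. For $r$ small enough we may write $\psi^+$ as a Laplace integral in the direction $\pi/4$. Integrating first in $s$, we find that this term contributes
\[
\frac1{2\pi\I}\Big(\psi(0)\frac{\ee^{\xi/r}}{\xi}+\int_0^{\ee^{\I\pi/4}\infty}\hat\psi^\uparrow(\eta)\,\frac{\ee^{(\xi-\eta)/r}}{\xi-\eta}\,\dd\eta\Big).
\]
This is holomorphic off the ray of integration, and its value on the right of the ray exceeds its value on the left by $\hat\psi^\uparrow(\xi)$. The terms on $[-r,0)$ are treated in the same way, with the direction $3\pi/4$.

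The sum of all contributions is thus holomorphic in the strip $|\RE\ze|<Nc$ slit along disjoint rays, which go upwards from the points $\pm nc$. In the lower half-plane it equals $\hat\ph^\downarrow$. Comparing it with $\hat\ph^\uparrow$ across the slits, we see that the continuation of $\hat\ph^\downarrow$ through the interval $(nc,(n+1)c)$, $n\ge0$, is
\begin{equation}\label{cross}
\hat\ph^\uparrow(\ze)+\sum_{j=1}^n\hat\psi_j^\uparrow(\ze-jc).
\end{equation}
The same formula holds on the negative side, with $\ze+jc$ and the other sequence $(\psi_j)$.

Let $\mathcal C^\uparrow$ be the span of the functions $\hat\psi^\uparrow(\ze-jc)$ with $\psi\in\cA$, $j\in\Z$, and define $\mathcal C^\downarrow$ likewise. By \eqref{cross}, each element of $\mathcal C^\downarrow$ continues through each interval of $\R\setminus c\Z$ to an element of $\mathcal C^\uparrow$. Solving \eqref{cross} for $\hat\ph^\uparrow$ gives the converse, by induction on $n$. A path of $\C\setminus c\Z$ can be deformed so as to cross $\R$ finitely many times. So $\hat\ph$ extends along it, and its branches lie in $\mathcal C^\uparrow$ or $\mathcal C^\downarrow$, whence the growth estimate.
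\end{proof}

To check \eqref{jump}, we now take $t$ real, so that the holes are centred on $\I H\Z$ with $H=|\om|$. The two sectors provide two sets of data, built with $\theta=\pi/4$ and $\theta=3\pi/4$. We write the first without superscript and the second with a star. Thus the star means $+$ if $t>0$ and $-$ if $t<0$. Put
\[
(\om_\rL,\om_\rR)=(\om_0,\om_1)\ \text{ if }t>0,\qquad
(\om_\rL,\om_\rR)=(-\om_1,-\om_0)\ \text{ if }t<0,
\]
and let $T_\rL,T_\rR$ be the translations by $\om_\rL,\om_\rR$. In both cases $\om_\rR=\I H+O(1)$ and $\om_\rR-\om_\rL=\kappa$. The number
\[
Q=\ee^{2\pi\I\om_\rR}
\]
is the product of $\ee^{-c/|t|}$ and a function holomorphic and non-zero at $t=0$.

\begin{Lm}\label{LemStokes}
For small real $t\neq0$ there are univalent maps commuting with $T_1$, $u$ and $u^*$ on $\{\IM X>H/4\}$, $d$ and $d^*$ on $\{\IM X<3H/4\}$, such that $u$ and $d$ have no constant term and
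\begin{gather}
u\,T_\rR U=T_\rR u,\qquad d\,T_\rR DT_\rL=T_\rL d\,T_\rR,\label{lin}\\
u\,d^{-1}u^*=d^*\quad\text{on the band }|\IM X-H/2|<H/8,\label{fact}\\
u^*U^*=T_\rL^{-1}u^*T_\rL,\qquad d^*D^*=T_\rR^{-1}d^*T_\rR,\qquad d^*\Phi^*=T_\rR^{-1}u\,T_\rR\Phi .\label{back}
\end{gather}
The identities involving a horn map hold near the corresponding end. On the band, the four maps move points by less than $H/50$.
\end{Lm}

\begin{proof}
Let $V_\rR$ be the lift of $\{\RE Z>R\}$ containing the point $X_0$ of $\ell^\att$, and $V_\rL$ the lift of $\{\RE Z<-R\}$ containing the point $-X_0$ of $\ell^\up$. Let $\Phi_\rR$ and $\Phi_\rL$ be their Fatou coordinates.

On a lifted half-plane where $\RE(tZ)\to-\infty$, we have $z\sim\mathrm{const}\cdot\ee^{tZ}$. Such a sheet is thus preserved, up to a bounded displacement of its boundary, by $\sigma_0=\vartheta F_t^{\circ k}$. By uniqueness, its Fatou coordinate is $\frac1t\log K_t+\mathrm{const}$, where $K_t$ is the Koenigs function at the origin. So $\sigma_0$ adds $\om_0$ to it. On a lifted half-plane where $\RE(tZ)\to+\infty$, the point $z$ tends to a point of the cycle, like $\ee^{-qtZ}$. Such a sheet is preserved by $\sigma_1=\vartheta$, and the Koenigs function of the cycle shows that $\sigma_1$ adds $\om_1$ to its Fatou coordinate.

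Put $(\sigma_\rL,\sigma_\rR)=(\sigma_0,\sigma_1)$ if $t>0$ and $(\sigma_\rL,\sigma_\rR)=(\sigma_1^{-1},\sigma_0^{-1})$ if $t<0$. These two maps commute and move $Z$ by $\I H+O(1)$. Each preserves the sheets on its own side, and
\[
\Phi_\rR\,\sigma_\rR=T_\rR\Phi_\rR,\qquad\Phi_\rL\,\sigma_\rL=T_\rL\Phi_\rL .
\]

Both $\ell^\up$ and $\ell^{\att*}$ run between $V_\rL$ and $V_\rR$, through the gap between the holes at $0$ and $\I H$. The upper half of $\ell^\up$ lies in $V_\rR$, and that of $\ell^{\att*}$ lies in $V_\rL$. Following orbits, define
\[
u=\Phi_\rR(\Phi^\up)^{-1},\quad d=\Phi_\rL(\Phi^\up)^{-1},\quad
u^*=\Phi_\rL(\Phi^{\att*})^{-1},\quad d^*=\Phi_\rR(\Phi^{\att*})^{-1},
\]
and normalize $\Phi_\rR,\Phi_\rL$ so that $u,d$ have no constant term. Orbits have slope $O(\eta)$, so those at heights between $H/8$ and $7H/8$ go from $V_\rL$ to $V_\rR$ and meet both lines. Along them $\Phi^\up$ and $\Phi^{\att*}$ are $Z+O((\varepsilon+\eta)H)$, by Lemma~\ref{LemFatou}. For $\varepsilon,\eta$ small, this gives the domains of the four maps, and \eqref{fact}. By Koebe's theorem, $u$ and $d$ are exponentially close to the identity near the band, and the last assertion follows.

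The curve $\sigma_\rR(\ell^\att)$ passes through the same gap as $\ell^\up$, with its upper half in $V_\rR$. It can be slid onto $\ell^\up$, so $\Phi^\up\sigma_\rR=T_\tau\Phi^\att$ for some constant $\tau$. As $\Phi_\rR(\Phi^\att)^{-1}=uU^{-1}$, we get $u\,T_\tau=T_\rR uU^{-1}$. The constant terms give $\tau=\om_\rR$. This proves the first relation of \eqref{lin}, and also $\Phi_\rR=T_\rR^{-1}u\,T_\rR\Phi^\att$, which is the last relation of \eqref{back}.

In the same way $\sigma_\rL(\ell^\att)$, $\sigma_\rR^{-1}(\ell^{\att*})$ and $\sigma_\rL^{-1}(\ell^{\att*})$ can be slid onto $\ell^\low$, $\ell^{\low*}$ and $\ell^{\up*}$. Comparing constant terms gives
\[
\Phi^\low\sigma_\rL=T_\rL\Phi^\att,\qquad
\Phi^{\low*}\sigma_\rR^{-1}=T_\rR^{-1}\Phi^{\att*},\qquad
\Phi^{\up*}\sigma_\rL^{-1}=T_\rL^{-1}\Phi^{\att*}.
\]
The lower halves of $\ell^\att$ and $\ell^\low$ lie in $\sigma_\rR^{-1}(V_\rL)$, whose Fatou coordinate is $\Phi_\rL\sigma_\rR=d\,T_\rR\Phi^\att=d\,T_\rR D\,\Phi^\low$. So the first identity gives the second relation of \eqref{lin}. Since $\Phi_\rR=d^*D^*\Phi^{\low*}$ and $\Phi_\rL=u^*U^*\Phi^{\up*}$, the other two give the rest of \eqref{back}.
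\end{proof}

Lemma~\ref{LemStokes} describes the Stokes phenomenon: one linearizes as in \eqref{lin}, refactorizes $u\,d^{-1}$ in the opposite order as in \eqref{fact}, and reads the new data from \eqref{back}. We now expand these operations in powers of $Q$.

\begin{Lm}\label{LemExp}
Each of the numbers $A_m^*-A_m$ and $\Phi^*(z)-\Phi(z)$, and the constant terms of $u^*$ and $d^*$, can be written for every $N$ as
\[
\sum_{1\le n<N}P_n\,Q^n+O(Q^N),\qquad t\to0 .
\]
Here each $P_n$ is a polynomial, with coefficients independent of $t$, in finitely many of the $A_j$, in $\ee^{\pm2\pi\I\kappa}$ and in $e_{\pm1}(\Phi(z))$.
\end{Lm}

\begin{proof}
Freeze the $A_j$ and $\kappa$, and regard $Q$ as an independent variable. Call a convergent series \emph{admissible} if its Taylor coefficients are polynomials in the $A_j$ and $\ee^{\pm2\pi\I\kappa}$, and if its polydisc of convergence and its bound are uniform in $t$. By \eqref{lin},
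\[
u=\lim_{n\to\infty}T_\rR^{-n}(T_\rR U)^n,\qquad
T_\rR^{-1}d\,T_\rR=\lim_{n\to\infty}T_\rL^n(T_\rL^{-1}D^{-1})^n .
\]
These are Koenigs limits, with multipliers $Q$ and $Q\ee^{-2\pi\I\kappa}$. As $|A_j|\le C^{|j|}$, they converge uniformly for small $Q$ in fixed half-planes. Put $x=e_1(X)$ and $y=Qe_{-1}(X)$, so that $Q=xy$. We obtain admissible series
\begin{equation}\label{ud}
u=\id+\sum_{m\ge1}u_m(Q)\,x^m,\qquad d=\id+\sum_{m\ge1}d_m(Q)\,y^m .
\end{equation}

A map $\id+\gamma(x,y)$ with $\gamma(0,0)=0$ acts by $(x,y)\mapsto(x\ee^{2\pi\I\gamma},y\ee^{-2\pi\I\gamma})$, and the admissible maps of this form constitute a group. So $u\,d^{-1}=\id+\gamma$ with $\gamma$ admissible. Let $\Pi$ be the projection which keeps the monomials $x^iy^j$ with $i\ge j$, and consider the equation
\begin{equation}\label{fix}
v=-\Pi\big[\gamma(x\ee^{2\pi\I v},y\ee^{-2\pi\I v})\big].
\end{equation}
In the Banach algebra of series converging absolutely on a small bidisc, the right-hand side is a contraction of the unit ball. Its terms of degree $n$ involve only the terms of $v$ of lower degree. Hence the solution $v$ is admissible, with $v(0,0)=0$. Put $u_\circ=\id+v$ and $d_\circ=(\id+\gamma)\,u_\circ$. Then $u_\circ-\id$ is an admissible series in $(Q,x)$. By \eqref{fix}, $d_\circ-\id$ is an admissible series in $(Q,y)$ which is divisible by $y$.

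Give $Q$ its actual value and let $\tau$ be the constant term of $d^*$. By Lemma~\ref{LemStokes} and Koebe's theorem, $|\tau|<H/40$, and $d^*T_{-\tau}$ is exponentially close to the identity near the line $\IM X=\frac12\IM\om_\rR$. By \eqref{fact}, so is $u^*T_{-\tau}$. Now $u^*T_{-\tau}-\id$ has only non-negative Fourier modes, and $d^*T_{-\tau}-\id$ has only negative ones. Thus $u^*T_{-\tau}-\id$ solves \eqref{fix} in the algebra of absolutely convergent Fourier series on this line. There $|x|=|y|=|Q|^{1/2}$, so the equation is again a contraction and has a unique small solution. Therefore
\[
u^*=u_\circ T_\tau,\qquad d^*=d_\circ T_\tau .
\]

Let $w=T_\rR^{-1}u\,T_\rR=\id+\sum u_m(Q)Q^me_m$. On bounded sets of the $X$-plane, $w$ and $d_\circ$ are of the form $\id+O(Q)$. They are power series in $Q$ whose coefficients are trigonometric polynomials, and so is $d_\circ^{-1}w-\id$. The map $d_\circ$ is univalent for $\IM X<H/2$, and $\Phi^*(z_0)=\Phi(z_0)=0$. So \eqref{back} gives
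\begin{equation}\label{newPhi}
\tau=d_\circ^{-1}w(0),\qquad\Phi^*=d_\circ^{-1}w(\Phi)-\tau .
\end{equation}
This proves the claim for $\tau$, for $\Phi^*(z)$ and for the constant term of $u^*$. Finally, by \eqref{back},
\[
U^*=T_{-\tau}\,u_\circ^{-1}\,(T_\rL^{-1}u_\circ T_\rL)\,T_\tau,\qquad
D^*=T_{-\tau}\,d_\circ^{-1}\,(T_\rR^{-1}d_\circ T_\rR)\,T_\tau .
\]
The first conjugation replaces $x$ by $Q\ee^{-2\pi\I\kappa}x$, and the second replaces $y$ by $e_{-1}(X)$. Each $A_m^*$ is therefore an admissible series in $Q$. On $\{y=0\}$ we have $\id+\gamma=U$, hence $u_\circ=U^{-1}$. On $\{x=0\}$ we have $v=0$, hence $T_\rR^{-1}d_\circ T_\rR=D$. So $A_m^*=A_m$ at $Q=0$.
\end{proof}

We can now conclude. Let $\cA$ be the algebra generated by the convergent series in $t$ and by the pairs $A_m$, $\Phi(z)$ and $e_{\pm1}(\Phi(z))$. By Lemma~\ref{LemExp}, each generator has an expansion \eqref{jump} for $t<0$. It has one for $t>0$ as well, with $\psi_n^-$ in place of $\psi_n^+$. Such expansions are stable under sums and products, so they exist for all elements of $\cA$. For $t>0$, substituting repeatedly the expansions of the $\psi_n$ turns them into the form \eqref{jump}. Lemma~\ref{LemCrit} applies, and Theorem~\ref{ThRes} is proved.

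\begin{Rem}\label{RemMove}
The proof is unchanged if $z\in\cP$ depends holomorphically on $t$. It also applies to the values of $\Phi^\up$ on the repelling petal, because $\Phi^{\up*}=(T_\rL^{-1}u^*T_\rL)^{-1}d\,\Phi^\up$. Degenerate resonances, with several cycles of petals, are not covered.
\end{Rem}

\begin{Rem}
For a fixed germ, resurgence in the dynamical variable is due to \'Ecalle \cite{Ec}; see \cite{DS} for a short proof. The perturbed Fatou coordinates are due to Douady and Lavaurs \cite{Do,La}. Their construction in sectors of large opening is taken from \cite{MRR}, and the transition map between the two Koenigs functions was studied by Glutsyuk \cite{Gl}. Relation \eqref{fact} is the compatibility condition of Christopher and Rousseau \cite{CR} (see \cite{Ro} for $q>1$), who used it to prove the summability of the horn maps in the parameter. Rib\'on \cite{Ri} proved multisummability for general unfoldings. These results concern the principal branch of the Borel transform; to our knowledge, its endless continuation and the description of its other branches are new. The idea that resurgence should follow from gluing data of this kind comes from Kontsevich and Soibelman \cite{KS}.
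\end{Rem}

\section{Large orders and linearization near a resonance}

Write $\tilde\Phi(z)=\sum_{n\ge0}\Phi_n(z)t^n$, so that $\Phi_0$ is the Fatou coordinate of $g_0$. Let $\rho$ be the value at $t=0$ of the holomorphic function $\frac1t+\frac q{\log\mu(t)}$.

\begin{Th}\label{ThDiv}
If all the $A_m$ vanish identically in $t$, then $\tilde\Phi(z)$ converges. Otherwise it diverges for every $z$ outside a discrete subset of $\cP$. In all cases, as $n\to\infty$,
\[
\Phi_n(z)=\frac{(n-1)!}{2\pi\I\,c^n}\Big[\big(\ee^{c\rho}+(-1)^n\ee^{-2\pi\I k/q}\big)B(z)+O(1/n)\Big],
\]
where
\[
B(z)=A_1(0)\big(\ee^{2\pi\I\Phi_0(z)}-1\big)-A_{-1}(0)\big(\ee^{-2\pi\I\Phi_0(z)}-1\big).
\]
\end{Th}

\noindent
The \'Ecalle-Voronin invariants of the limit germ are thus the Stokes constants of the perturbation series. If $F_0$ is a rational map of degree at least $2$, then $g_0$ does not embed in a holomorphic flow near $0$ \cite{Sz,Ba}. Its horn maps are then not both trivial, and the divergent case occurs.

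\begin{proof}
By Theorem~\ref{ThRes}, $A_j^+$ vanishes identically if and only if $A_j^-$ does. If all the $A_j$ vanish, then $w=d_\circ=\id$. By \eqref{newPhi}, $\Phi^+(z)$ and $\Phi^-(z)$ glue into a bounded holomorphic function on a punctured disc, and the series converges.

Let $m\ge1$ be such that $A_j\equiv0$ for $0<|j|<m$. The Fourier coefficients of \eqref{lin} give $u_j=0$ for $j<m$ and $u_m=A_m/(1-Q^m)$. Those of \eqref{back} show that the first mode of $d^*$ is $A_{-m}^*Q^me_{-m}/(1-Q^m)$. On bounded sets we therefore have
\[
w=\id+Q^mA_me_m+O(Q^{m+1}),\qquad d_\circ=\id+Q^mA_{-m}e_{-m}+O(Q^{m+1}),
\]
and \eqref{newPhi} becomes
\begin{equation}\label{first}
\Phi^*-\Phi=Q^m\big[A_m\,(e_m(\Phi)-1)-A_{-m}\,(e_{-m}(\Phi)-1)\big]+O(Q^{m+1}).
\end{equation}
Take the largest such $m$. Then $(A_m,A_{-m})=t^l(\alpha,\alpha')+O(t^{l+1})$ for some $l\ge0$ and $(\alpha,\alpha')\ne(0,0)$. The function $\alpha(e_m(\Phi_0)-1)-\alpha'(e_{-m}(\Phi_0)-1)$ vanishes only on a discrete subset of $\cP$. Outside this subset the two Borel sums differ, so the series diverges.

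Now use \eqref{first} with $m=1$. For $t>0$ we have $Q=\ee^{-c/t}(\ee^{c\rho}+O(t))$ and $\Phi^--\Phi^+=-Q(B+O(t))$. For $t<0$ we have $Q=\ee^{c/t}\ee^{-2\pi\I k/q}$ and $\Phi^--\Phi^+=Q(B+O(t))$. By \eqref{CH},
\[
\Phi_n(z)=-\frac1{2\pi\I}\int_{-r}^r(\Phi^--\Phi^+)(z,s)\,\frac{\dd s}{s^{n+1}}+O(C^n).
\]
The formula follows from $\int_0^\infty\ee^{-c/s}s^{-n-1}\dd s=(n-1)!\,c^{-n}$.
\end{proof}

We turn to the linearization of $F_t$. For $t<0$ the origin is attracting. Its Koenigs function $K_t(z)=z+O(z^2)$ satisfies $K_t\circ F_t=F_t'(0)K_t$, and $t\to0^-$ is the radial approach of the multiplier to $\lambda_0$.

\begin{Th}\label{ThKoenigs}
There is a pair $\nu$, satisfying the conclusions of Theorem~\ref{ThRes}, such that for $z\in\cP$ and small $t<0$,
\[
\log K_t(z)=-\frac{t}{\log\mu(t)}\log(-t)+\nu^+(t)+t\,\Phi^+(z,t)+t\sum_{m\ge1}u_m(Q)\,Q^me_m\big(\Phi^+(z,t)\big).
\]
Here $Q=\ee^{-2\pi\I\om_0}$, the $u_m$ are given by \eqref{ud}, and the series converges. In particular, $\log K_t(z)+\frac t{\log\mu(t)}\log(-t)$ has the $c\Z$-resurgent asymptotic expansion $\tilde\nu+t\,\tilde\Phi(z)$.
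\end{Th}

\noindent
For the family $\lambda z+z^2$, the critical orbit at $t=0$ enters $\cP$. By Remark~\ref{RemMove}, the theorem applies to Yoccoz's function \cite{Yo}, the value of the Koenigs function at the critical point, at every root of unity.

\begin{proof}
Let $t$ lie in a closed subsector of $S^\pm$. On one half of $\ell^\att$ we have $\RE(tZ)\to-\infty$ and $z\to0$. Continue $\log z$ along it from the principal value at $X_0$. By \eqref{time}, $\frac1t\log z-Z$ tends to $\frac1{qt}(\log|t|+O(1))$ at the end of this half-line.

Put $\chi=\Phi^\att-Z$ and $I(Z)=\int_Z^{g_t(Z)}\chi$. Since $\chi\circ g_t=\chi-a$, we have $I'=a'\chi-a(1+a')$. On the half-line, $\chi=O(|Z|)$, $a=O(z)$ and $a'=O(z(t-z^q))$. By \eqref{time}, this gives $I'=O(|Z|^{-1/q}\ee^{-\delta'|tZ|})$ for some $\delta'>0$. So $I$ has a limit at the end, which is $O(1/t)$. The same estimates hold in the cone swept out when $\theta$ varies slightly. Hence
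\[
\beta^\pm(t)=\lim\Big(\frac1t\log z-Z-I(Z)\Big)
\]
is holomorphic in $t$. Take the branches of $\log(-t)$ on $S^+$ and $S^-$ which are real for $t<0$, and set
\[
\nu^\pm=t\Big(\beta^\pm+\frac{\log(-t)}{\log\mu(t)}\Big).
\]
The terms in $\log|t|$ cancel up to $O(t\log|t|)$, so $\nu$ is a pair.

For real $t$, the half-line ends in a half-plane whose Fatou coordinate is $\frac1t\log K_t+\mathrm{const}$. Its transition with $\Phi^\att$ tends to a translation, so $\chi$ converges, and $\beta$ is the limit of $\frac1t\log K_t-\Phi^\att$.

Suppose $t<0$. The half-plane is $V_\rR$ for both sets of data, and $\Phi_\rR=w\,\Phi^\att=d^*\Phi^{\att*}$. Hence
\begin{equation}\label{Koe}
\tfrac1t\log K_t=\beta+w(\Phi),\qquad\beta^*=\beta+\tau,
\end{equation}
where $\tau$ is the constant term of $d^*$.

Suppose $t>0$. Write $\frac1t\log K_t=\Phi_\rL+h$ on $V_\rL$, where $h$ is a constant and $\log z$ is continued above the hole at $0$. Then $\beta^*=h+\tau'$, where $\tau'$ is the constant term of $u^*$. The map $\sigma_\rR=\vartheta$ does not change $\log z$, and $\Phi^\up\vartheta=\Phi^\att+\om_1$. As $d$ has no constant term, $\beta=h+\om_1$. Thus $\beta^+-\beta^-=\frac{2\pi\I}{\log\mu}+\tau'$. The two branches of $\log(-t)$ differ by $-2\pi\I$, so $\nu^+-\nu^-=t\tau'$.

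By Lemma~\ref{LemExp}, property \eqref{jump} therefore persists when $\nu$ is adjoined to $\cA$, and Lemma~\ref{LemCrit} applies to $\nu$. The announced formula is the first identity of \eqref{Koe}.
\end{proof}

\begin{Rem}
Resurgence at resonances was established by Marmi and Sauzin \cite{MS} for the cohomological equation, which is the linearized form of the conjugacy problem. For the nonlinear problem, the leading term at a resonance was computed in \cite{BMS}. Theorem~\ref{ThKoenigs} gives the full expansion for the nonlinear problem, including all its exponentially small terms.
\end{Rem}

\end{document}
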